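# Typical distances and cutoff on superspecial isogeny graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $g\ge 2$ and a prime $\ell$. We show that almost all pairs of principally polarised superspecial abelian varieties of dimension $g$ in characteristic $p$ are at distance $\log_\ell p+O(1)$ in the $(\ell,\ldots,\ell)$-isogeny graph. The non-backtracking isogeny walk from a typical vertex has cutoff at $\log_\ell p$ with a bounded window. Both results are optimal, although the graphs are in general not Ramanujan. For every $n>p$ prime to $p$, a positive proportion of all pairs is joined by an $(n,\ldots,n)$-isogeny. The proofs are unconditional and use the polynomial method for Siegel modular forms modulo $p$.

## §1. Introduction

The supersingular elliptic curves in characteristic $p$, joined by isogenies of degree $\ell$, form a Ramanujan graph, see Pizer [25]. On such a graph almost all distances are as small as the number of vertices permits, and the random walk has cutoff, see Lubetzky and Peres [19]. Under a girth condition the non-backtracking walk has a bounded cutoff window, see Nestoridi and Sarnak [21]. Rapid mixing on these graphs underlies the hash function of Charles, Goren and Lauter [4].

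In dimension $g\geq 2$ the vertices are the principally polarised superspecial abelian varieties, and the edges are the quotients by Lagrangian subgroups of the $\ell$-torsion. Put $d=g(g+1)/2$. The number of vertices is of order $p^d$, and a ball of radius $k$ contains $O(\ell^{kd})$ of them. So about $\log_\ell p$ steps are needed to reach most vertices, and the question is whether this many suffice. It matters for the hash function of Castryck, Decru and Smith [3] and for the algorithm of Costello and Smith [5], who took the Ramanujan property as a hypothesis. Florit and Smith [12] studied distances and mixing, and computed diameters for $g=\ell=2$ and $p\le 601$.

Jordan and Zaytman [16] proved that the graphs are connected, and found that they are in general not Ramanujan. Aikawa, Tanaka and Yamauchi [1] obtained a spectral gap independent of $p$. Corte-Real Santos, Kir, Taïbi and Wesolowski have bounded the spectrum in every dimension by means of Arthur's classification; see the account in Dang [6]. The non-backtracking walk is studied by Decru and Reijnders [7]. Estimates based on the largest non-trivial eigenvalue give mixing in $O(\log p)$ steps, but non-tempered eigenvalues prevent them from giving the constant $1$.

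The usual substitute for the Ramanujan property is the density hypothesis of Sarnak and Xue [26], which determines typical distances up to a factor $1+o(1)$, see Golubev and Kamber [14]. Katsura and Yamauchi [17] prove a density theorem for a related family of graphs in dimension two.

We answer the question for all $g\ge2$ and all $\ell$, with a bounded additive error. The proportion of pairs whose distance differs from $\log_\ell p$ by more than $r$ decays exponentially in $r$, uniformly in $p$. The non-backtracking walk from a typical vertex passes from unmixed to mixed in a bounded number of steps around $\log_\ell p$. As far as we know, this is new already for $g=2$.

The argument rests on two opposing facts. A non-zero modular form of weight $w$ vanishes at a proportion $O(w/p)$ of the superspecial points. On the other hand, the Hecke correspondence of level $n$ satisfies no equation of degree much smaller than $n$, as its $q$-expansion shows. If the superspecial points of the correspondence were concentrated on few pairs, interpolation would produce such an equation. This is the polynomial method in the form used by Dvir [8], and the first fact is an analogue of the Schwartz–Zippel lemma with multiplicities [9]. A spectral gap then turns non-concentration into equidistribution, as in Sarnak and Xue [26] and Bourgain and Gamburd [2].

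The paper is organised as follows. In §2 we describe the graph and the walk. The zeros of a modular form on the superspecial locus are counted in §3, and in §4 we construct forms that do not vanish on the Hecke correspondence. These results are combined in §5 into a non-concentration estimate for isogenies of arbitrary degree. In §6 we deduce the theorems on cutoff and distances.

*Notation.* Throughout, $g\ge2$, $d=g(g+1)/2$, $\mathbb F=\overline{\mathbb F}_p$, $\ell\ne p$ is a prime, and $n\ge1$ is prime to $p$. Abelian varieties are principally polarised, and isomorphisms preserve the polarisation. The letters $c,C$ denote positive constants which may change from line to line. They depend only on $g$, except in §6, where they may also depend on $\ell$. They never depend on $p$ or $n$.

## §2. The isogeny graph and the non-backtracking walk

Let $X$ be the set of isomorphism classes of superspecial abelian varieties of dimension $g$ over $\mathbb F$. Let $\mu$ be the probability measure on $X$ with $\mu(A)$ proportional to $1/|\operatorname{Aut}A|$. The mass formula [10], [15] reads
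$$
\sum_{A\in X}\frac1{|\operatorname{Aut}A|}=\prod_{i=1}^g\frac{|B_{2i}|}{4i}\bigl(p^i+(-1)^i\bigr),
\tag{2.1}
$$
with $B_{2i}$ the Bernoulli numbers. The group $\operatorname{Aut}A$ acts faithfully on $A[3]$ if $p\neq3$, and on $A[4]$ if $p=3$, so its order is bounded in terms of $g$. Hence
$$
c\,p^{-d}\le\mu(A)\le C\,p^{-d},\qquad A\in X.
\tag{2.2}
$$

A *Lagrangian of level $n$* in $A$ is a subgroup $H\subset A[n]$ which is isotropic for the Weil pairing and isomorphic to $(\mathbb Z/n)^g$. The set $L_n(A)$ of these has
$$
N(n)=n^d\prod_{v\mid n}\prod_{i=1}^g(1+v^{-i})
$$
elements, where $v$ runs through the prime divisors of $n$. The quotient $A/H$ carries a natural principal polarisation, and $A\to A/H$ is called an $(n,\ldots,n)$-isogeny. It is étale, so $A/H\in X$ if $A\in X$. We put
$$
P_n(A,A')=\frac{\#\{H\in L_n(A)\mid A/H\cong A'\}}{N(n)},\qquad \nu_n(A,A')=\mu(A)P_n(A,A').
$$
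Thus $\nu_n$ is a probability measure on $X\times X$. The $\ell$-isogeny graph joins $A$ to $A/H$ for $H\in L_\ell(A)$. We denote its graph distance by $\operatorname{dist}$.

**Proposition 2.1.** (i) *A ball of radius $k$ in the $\ell$-isogeny graph has at most $C\ell^{kd}$ vertices.*

(ii) *Let $k,j\ge1$. For $H_1\in L_{\ell^k}(A)$, let $D\in L_\ell(A/H_1)$ be the image of $A[\ell]$. Then $H\mapsto(H[\ell^k],H/H[\ell^k])$ is a bijection from $L_{\ell^{k+j}}(A)$ onto the set of pairs*
$$
(H_1,H_2),\qquad H_1\in L_{\ell^k}(A),\quad H_2\in L_{\ell^j}(A/H_1),\quad H_2\cap D=0 .
$$
*For each $H_1$ there are $\ell^{jd}$ choices of $H_2$.*

*Remark 2.2.* By (ii), $P_{\ell^k}(A,\cdot)$ is the law after $k$ steps of the following walk. At each step we choose uniformly a Lagrangian of level $\ell$ meeting the kernel of the dual of the previous step trivially. These steps are the good extensions of [3], and we call this the non-backtracking walk.

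*Proof.* (i) A path of length $j$ from $A$ ends at the quotient of $A$ by a maximal isotropic subgroup of $A[\ell^j]$. The orbits of the symplectic group on such subgroups are indexed by $0\le e_1\le\cdots\le e_g\le j/2$, the subgroup being isomorphic to $\bigoplus_i(\mathbb Z/\ell^{e_i}\oplus\mathbb Z/\ell^{j-e_i})$. By the formula for the volume of a Cartan double coset [20, §3.2], such an orbit has at most
$$
C\,\ell^{\sum_i(g+1-i)(j-2e_i)}=C\,\ell^{jd}\prod_i\ell^{-2(g+1-i)e_i}
$$
elements. Now sum the geometric series over the $e_i$ and over $j\le k$.

(ii) Given $H$, write the Tate module of $A$ as a sum $M\oplus M'$ of Lagrangian submodules with $H=\ell^{-k-j}M/M$. The Tate module of $A/H_1$ is $\ell^{-k}M\oplus M'$. So $D=\ell^{-1}M'/M'$ and $H_2=\ell^{-k-j}M/\ell^{-k}M$ are Lagrangians with trivial intersection, and the map is well defined. It is clearly injective.

The Lagrangians of level $\ell^j$ meeting $D$ trivially are the graphs of symmetric $g\times g$ matrices over $\mathbb Z/\ell^j$, so there are $\ell^{jd}$ of them. Since $N(\ell^{k+j})=N(\ell^k)\ell^{jd}$, the map is bijective. ∎

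## §3. Zeros of modular forms on the superspecial locus

In this section $p\ne3$. Let $\mathcal A$ be the moduli scheme over $\mathbb Z[1/3,\zeta_3]$ of abelian varieties of dimension $g$ with symplectic level $3$ structure. Let $\mathbb E$ be the Hodge bundle and $\omega=\det\mathbb E$. We use the following results of Faltings and Chai [11, Ch. IV–V].

- $\mathcal A$ is smooth of relative dimension $d$, and $\omega$ is ample on it. Its geometric fibres are irreducible. The same holds for any level $m\geq3$ over $\mathbb Z[1/m,\zeta_m]$.
- $\mathcal A$ has a smooth projective toroidal compactification $\overline{\mathcal A}$. The bundle $\omega$ extends to $\overline{\mathcal A}$, and a power of the extension is generated by global sections.
- Every section of $\omega^w$ on $\mathcal A_{\mathbb F}$ extends to $\overline{\mathcal A}_{\mathbb F}$. This is the Koecher principle, which needs $g\ge2$.

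Let $\mathcal S\subset\mathcal A(\mathbb F)$ be the finite set of superspecial points. A class $A\in X$ has $|\mathrm{Sp}_{2g}(\mathbb Z/3)|/|\operatorname{Aut}A|$ points above it. So the uniform measure on $\mathcal S$ projects to $\mu$, and $|\mathcal S|\ge cp^d$ by (2.1).

**Theorem 3.1.** *If $w\geq1$ and $\Phi$ is a non-zero section of $\omega^w$ on $\mathcal A_{\mathbb F}$, then*
$$
\frac1{|\mathcal S|}\sum_{x\in\mathcal S}\operatorname{ord}_x\Phi\le C\,\frac wp .
$$

*Remark 3.2.* Here $\operatorname{ord}_x\Phi$ is the largest $r$ with $\Phi\in\mathfrak m_x^r\omega^w$. For elliptic curves the corresponding statement is a consequence of the valence formula.

*Proof.* We first cut out $\mathcal S$ by forms of weight $O(p)$. Since $\omega$ is ample, there is an $e\geq1$ such that $\mathbb E\otimes\omega^e$ and $\mathbb E^\vee\otimes\omega^e$ are generated by global sections on $\mathcal A$. This $e$ is chosen over $\mathbb Z[1/3,\zeta_3]$, so it does not depend on $p$.

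On $\mathcal A_{\mathbb F}$ the Verschiebung induces a map $V\colon\mathbb E\to\mathrm{Fr}^*\mathbb E$, where $\mathrm{Fr}$ is the absolute Frobenius. This map vanishes at $x$ if and only if $x\in\mathcal S$, see Oort [24]. For sections $s$ of $\mathbb E\otimes\omega^e$ and $t$ of $\mathbb E^\vee\otimes\omega^e$, the pairing
$$
\langle\mathrm{Fr}^*t,Vs\rangle
$$
is a section of $\omega^m$ with $m=(p+1)e$. The sections $s$ and $\mathrm{Fr}^*t$ generate their bundles. Hence the span $\mathcal U$ of these pairings has common zero locus exactly $\mathcal S$ in $\mathcal A_{\mathbb F}$.

Let $Z_1\subset\mathcal A_{\mathbb F}$ be the zero scheme of $\Phi$. For $i=1,\ldots,d-1$, choose $u_i\in\mathcal U$ which does not vanish identically on any component of $Z_i$, and let $Z_{i+1}$ be the zero scheme of $u_i$ on $Z_i$. This is possible because $\mathcal S$ is finite and $\mathbb F$ is infinite. Each $Z_i$ is empty or a local complete intersection of pure dimension $d-i$. In particular, the cycle $[Z_{i+1}]$ is the intersection of $[Z_i]$ with the divisor of $u_i$, see [13, Lemma 1.7.2].

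Let $\delta_i$ be the intersection number of $\omega^{d-i}$ with the closure of $[Z_i]$ in $\overline{\mathcal A}_{\mathbb F}$. The sections $\Phi$ and $u_i$ extend to $\overline{\mathcal A}_{\mathbb F}$. Since $\omega$ is nef, effective cycles in the boundary contribute non-negatively to all intersection numbers with $\omega$. Therefore
$$
\delta_1\le w\,\delta_0,\qquad \delta_{i+1}\le m\,\delta_i ,
$$
where $\delta_0$ is the top self-intersection number of $\omega$. By flatness $\delta_0$ is independent of $p$. It follows that the finite scheme $Z_d$ has length at most $\delta_0wm^{d-1}\le Cwp^{d-1}$.

Finally, let $x\in\mathcal S$ and $r=\operatorname{ord}_x\Phi$. All $u_i$ vanish at $x$, so the local ring $\mathcal O_x/(u_1,\ldots,u_{d-1})$ has positive dimension. Its quotient by the $r$-th power of the maximal ideal thus has length at least $r$. Hence $Z_d$ has length at least $r$ at $x$. Summing over $x$ and dividing by $|\mathcal S|\geq cp^d$ proves the theorem. ∎

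## §4. Modular forms on the Hecke correspondence

A Siegel modular form of degree $g$ and level one has a Fourier expansion $\sum_Sc(S)q^S$ over the positive semi-definite half-integral matrices. We identify the group of half-integral symmetric matrices with $\mathbb Z^d$ by the coordinates $S_{ii}$ and $2S_{ij}$, $i<j$. We order this group first by the trace and then lexicographically.

The order is compatible with addition, and there are only finitely many semi-definite $S$ of each trace. So every non-zero series has a least exponent with non-zero coefficient, its *leading exponent*. Leading exponents add under multiplication. The next proposition is a standard argument with leading exponents, cf. Okounkov [23].

**Proposition 4.1.** *There are Siegel modular forms $f_0,\ldots,f_d$ of level one and of a common weight $w_0$, with integer Fourier coefficients, whose leading exponents $S_0,\ldots,S_d\in\mathbb Z^d$ are affinely independent.*

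*Proof.* Let $M_w$ be the space of complex forms of level one and weight $w$. Since $\omega$ is ample on the minimal compactification, $\dim M_w\ge cw^d$ for infinitely many $w$. The space $M_w$ has a basis with integer Fourier coefficients [11, Ch. V]. By Gaussian elimination over $\mathbb Q$, forms with integer coefficients realise $\dim M_w$ different leading exponents.

By Siegel's estimate [18, §4], a non-zero form of weight $w$ has a non-zero coefficient with $\operatorname{tr}S\le Cw$. So all these leading exponents lie in a box of side $Cw$. An affine hyperplane contains at most $Cw^{d-1}$ lattice points of this box. For a suitable large $w$ the leading exponents are therefore not contained in a hyperplane. ∎

We fix such forms, and an integer $B\geq1$ bounding the absolute values of the coordinates of all $S_i-S_j$. We call $p$ *large* if $p\neq3$ and $p$ divides none of the leading coefficients of the $f_i$. This excludes finitely many primes, depending only on $g$.

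By the $q$-expansion principle [11, Ch. V], each $f_i$ is defined over $\mathbb Z$. It assigns to an abelian variety $A$ over any base an element $f_i(A)$ of $\omega_A^{w_0}$. Write $f=(f_0,\ldots,f_d)$.

Let $R(x,y)\in\mathbb F[x_0,\ldots,x_d,y_0,\ldots,y_d]$ be homogeneous of degree $a$ in $x$ and of degree $b$ in $y$. For $H\in L_n(A)$ the isogeny $\pi\colon A\to A/H$ is étale, so $\pi^*\colon\omega_{A/H}\to\omega_A$ is an isomorphism. We define
$$
F_R(A,H)=R\bigl(f(A),\pi^*f(A/H)\bigr),\qquad \Phi_R(A)=\prod_{H\in L_n(A)}F_R(A,H).
\tag{4.1}
$$
Let $\mathcal A'\to\mathcal A_{\mathbb F}$ be the finite étale cover classifying symplectic structures of level $3n$. On $\mathcal A'$ each factor in (4.1) is a section of $\omega^{(a+b)w_0}$. The product is invariant under the covering group, so $\Phi_R$ is a section of $\omega^{(a+b)w_0N(n)}$ on $\mathcal A_{\mathbb F}$.

**Proposition 4.2.** *If $p$ is large, $R\ne0$ and $aB<n$, then $\Phi_R\neq0$.*

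*Proof.* Suppose $\Phi_R=0$. Since $\mathcal A'$ is irreducible, one of the factors vanishes identically. The group $\mathrm{Sp}_{2g}(\mathbb Z/3n)$ acts on $\mathcal A'$ and permutes the factors transitively, so they all vanish. Thus $F_R(A,H)=0$ for every pair $(A,H)$ over every extension field of $\mathbb F$.

We apply this to Mumford's family $A=\mathbb G_m^g/q^{\mathbb Z^g}$, on which $q$-expansions are computed, with $H$ the $n$-torsion of $\mathbb G_m^g$. Raising to the $n$-th power identifies $A/H$ with the same family with $q$ replaced by $q^n$. It multiplies the canonical generator of $\omega$ by $n^g$. Writing $R=\sum r_{\alpha\beta}x^\alpha y^\beta$ and cancelling a power of $n$, we obtain
$$
\sum_{|\alpha|=a,\ |\beta|=b}r_{\alpha\beta}\,f(q)^\alpha f(q^n)^\beta=0
\tag{4.2}
$$
as a formal series over $\mathbb F$.

Since $p$ is large, the leading exponent of $f(q)^\alpha f(q^n)^\beta$ is
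$$
\sum_i\alpha_iS_i+n\sum_i\beta_iS_i .
$$
Suppose that $(\alpha,\beta)$ and $(\alpha',\beta')$ give the same exponent. Then $\sum_i(\alpha_i-\alpha'_i)S_i$ lies in $n\mathbb Z^d$. Its coordinates have absolute value at most $aB<n$, so it is zero. Affine independence gives $\alpha=\alpha'$, and then $\beta=\beta'$.

So the terms of (4.2) have distinct leading exponents. The least of them with $r_{\alpha\beta}\ne0$ cannot cancel, a contradiction. ∎

## §5. Non-concentration for isogenies of arbitrary degree

We now show that $\nu_n$ gives little mass to every small set of pairs. No condition on the factorisation of $n$ is needed.

**Theorem 5.1.** *For all $p$, all $n$ prime to $p$ and all $\Sigma\subset X\times X$,*
$$
\nu_n(\Sigma)\le C\left(\frac{|\Sigma|^{1/(2d)}}p+\frac{|\Sigma|^{1/d}}{np}\right).
$$

**Corollary 5.2.** (i) *If $n>p$, then $\nu_n(\Sigma)\le C\,(\mu\times\mu)(\Sigma)^{1/(2d)}$ for all $\Sigma\subset X\times X$.*

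(ii) *At least $c\,p^d\min(n,p)^d$ pairs in $X\times X$ are joined by an $(n,\ldots,n)$-isogeny. For $n>p$ this is a positive proportion of all pairs.*

*Proof.* For (i), use $|\Sigma|\le Cp^{2d}(\mu\times\mu)(\Sigma)$, which follows from (2.2). For (ii), take for $\Sigma$ the support of $\nu_n$. ∎

*Remark 5.3.* The number of pairs in (ii) is trivially at most $|X|\min(N(n),|X|)$. So the lower bound has the correct order for all $n>p$ and for all prime powers $n$.

*Proof of Theorem 5.1.* We may assume $\Sigma\neq\emptyset$. After enlarging $C$ we may also assume that $p$ is large. Put
$$
s=d^2|\Sigma|^{1/d},\qquad t=\min(\sqrt s,\,n/B),\qquad a=\lceil t\rceil-1,\qquad b=\lfloor s/t\rfloor .
$$
Then $b\geq1$, $aB<n$ and $(a+1)(b+1)>s$. Moreover,
$$
a+b\le t+s/t\le2\sqrt s+Bs/n .
\tag{5.1}
$$
The space of polynomials of bidegree $(a,b)$ has dimension
$$
\binom{a+d}d\binom{b+d}d\ge\frac{(a+1)^d(b+1)^d}{(d!)^2}>\frac{s^d}{d^{2d}}=|\Sigma| .
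$$

For $(A,A')\in\Sigma$, choose generators of $\omega_A$ and $\omega_{A'}$. The equation $R(f(A),f(A'))=0$ is then one linear condition on $R$. By bihomogeneity it does not depend on the chosen generators. Hence some $R\neq0$ of bidegree $(a,b)$ satisfies all these conditions. For this $R$,
$$
F_R(A,H)=0\qquad\text{whenever }(A,A/H)\in\Sigma .
$$

By Proposition 4.2, $\Phi_R$ is a non-zero form of weight $(a+b)w_0N(n)$. Let $x\in\mathcal S$ lie above $A$. Orders of vanishing can be computed on the étale cover $\mathcal A'$, where $\Phi_R$ is the product (4.1). Therefore
$$
\operatorname{ord}_x\Phi_R\ge\#\{H\in L_n(A)\mid (A,A/H)\in\Sigma\}.
$$
Averaging over $x\in\mathcal S$ and applying Theorem 3.1 gives
$$
N(n)\,\nu_n(\Sigma)\le C\,\frac{(a+b)w_0N(n)}p .
$$
The factor $N(n)$ cancels, and (5.1) completes the proof. ∎

## §6. Cutoff and typical distances

From now on constants may depend on $g$ and $\ell$. Put $\kappa=1/(8d)$, and let
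$$
\Delta_k(A)=\max_{Z\subset X}\bigl|P_{\ell^k}(A,Z)-\mu(Z)\bigr|
$$
be the total variation distance from $\mu$ of the non-backtracking walk started at $A$.

**Theorem 6.1.** *For all $p\ne\ell$ and all $k\ge0$,*
$$
\sum_{A\in X}\mu(A)\,\Delta_k(A)\le C\left(\frac p{\ell^k}\right)^{\kappa},
\qquad
\min_{A\in X}\Delta_k(A)\ge1-C\left(\frac{\ell^k}p\right)^{d}.
$$

**Corollary 6.2.** *For all $p\neq\ell$ and all $r\ge0$,*
$$
(\mu\times\mu)\bigl\{(A,A')\ \big|\ |\operatorname{dist}(A,A')-\log_\ell p|>r\bigr\}\le C\ell^{-\kappa r}.
$$
*The same bound holds for the uniform measure on $X\times X$.*

*Proof.* Let $k=\lfloor\log_\ell p+r\rfloor$. If $\operatorname{dist}(A,A')>k$, then $P_{\ell^k}(A,A')=0$. So for fixed $A$ these $A'$ have measure at most $\Delta_k(A)$, whose average is at most $C\ell^{-\kappa r}$.

By Proposition 2.1(i) and (2.2), a ball of radius $\log_\ell p-r$ has measure at most $C\ell^{-dr}$. The last statement follows from (2.2). ∎

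*Proof of Theorem 6.1.* The support of $P_{\ell^k}(A,\cdot)$ has at most $N(\ell^k)\le C\ell^{kd}$ elements. By (2.2) it has measure at most $C(\ell^k/p)^d$, which gives the second inequality.

For the first inequality, let $\widetilde X$ be the set of isomorphism classes of pairs $(A,D)$ with $A\in X$ and $D\in L_\ell(A)$. Let $\tilde\mu$ be the law of such a pair when $A$ has law $\mu$ and $D$ is uniform. For $j\ge1$ and a function $\psi$ on $X$, define a function on $\widetilde X$ by
$$
(U_j\psi)(A,D)=\ell^{-jd}\sum_{H\in L_{\ell^j}(A),\ H\cap D=0}\psi(A/H).
$$
We use the following estimate, whose proof is given afterwards.

**Lemma 6.3.** *If $\psi$ has mean zero, then $\|U_j\psi\|_{L^2(\tilde\mu)}\le C\ell^{-j/4}\|\psi\|_{L^2(\mu)}$.*

Let $k_0$ be the least integer with $\ell^{k_0}>p$, and put $n=\ell^{k_0}$. The inequality is trivial for $k\le k_0$, so let $k=k_0+j$ with $j\ge1$. For $t\ge1$ define
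$$
\Sigma=\{(A,A')\mid\nu_n(A,A')>t\,\mu(A)\mu(A')\}.
$$
Then $(\mu\times\mu)(\Sigma)\le1/t$, so Corollary 5.2(i) yields
$$
\nu_n(\Sigma)\le Ct^{-1/(2d)}.
\tag{6.1}
$$

Fix $A$ and choose $H_1\in L_n(A)$ uniformly. Let $D$ be the image of $A[\ell]$ in $A/H_1$. By Proposition 2.1(ii),
$$
\sum_{A'}P_{\ell^k}(A,A')\,\psi(A')=\mathbf E\bigl[(U_j\psi)(A/H_1,D)\bigr].
\tag{6.2}
$$
Let $\varepsilon_A$ be the probability that $(A,A/H_1)\in\Sigma$. Restrict the law of $(A/H_1,D)$ to the complementary event, and let $\varphi_A$ be the density of this restriction with respect to $\tilde\mu$.

Off $\Sigma$ we have $P_n(A,A')\le t\mu(A')$. Each class in $\widetilde X$ above $A'$ has measure at least $\mu(A')/N(\ell)$. Thus $0\le\varphi_A\le tN(\ell)$. Since $\|\varphi_A\|_1\le1$, we get $\|\varphi_A\|_2\le C\sqrt t$.

Now take $\psi=1_Z-\mu(Z)$ in (6.2). Since $|\psi|\le1$, the Cauchy–Schwarz inequality and Lemma 6.3 give
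$$
\Delta_k(A)\le\varepsilon_A+C\sqrt t\,\ell^{-j/4}.
$$
The average of $\varepsilon_A$ is $\nu_n(\Sigma)$. Choosing $t=\ell^{j/4}$ and using (6.1), we find
$$
\sum_A\mu(A)\Delta_k(A)\le C\ell^{-j/(8d)}+C\ell^{-j/8}\le C\ell^{-\kappa j}.
$$
Since $\ell^{-j}\le\ell p/\ell^k$, the theorem follows. ∎

*Proof of Lemma 6.3.* Let $G=\mathrm{PGSp}_{2g}(\mathbb Q_\ell)$, let $K$ be the image of $\mathrm{GSp}_{2g}(\mathbb Z_\ell)$, and let $K(\ell)$ be the image of its principal congruence subgroup of level $\ell$. Let $G^+$ be the image of $\mathrm{Sp}_{2g}(\mathbb Q_\ell)$.

We use the $\ell$-adic uniformisation of the isogeny graph [1], [16]. There is a cocompact lattice $\Gamma\subset G$ with $X=\Gamma\backslash G/K$, where $x\in G$ corresponds to the abelian variety with Tate module $x\mathbb Z_\ell^{2g}$. The invariant probability measure on $\Gamma\backslash G$ projects to $\mu$.

The subgroup $G^+K$ has index two in $G$, and consists of the elements whose multiplier has even valuation. The graph is not bipartite [16], so $\Gamma G^+K=G$. Hence a function on $\Gamma\backslash G$ which is right invariant under both $G^+$ and $K$ is constant.

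Regard $\psi$ as a $K$-fixed vector in $L^2(\Gamma\backslash G)$. Since $G^+$ is normal, the projection of $\psi$ onto the $G^+$-fixed vectors is again $K$-fixed. It is therefore constant, and so it is zero. Thus $\psi$ lies in the orthogonal complement $\mathcal H$ of the $G^+$-fixed vectors.

Write $\mathbb Z_\ell^{2g}=M\oplus M'$ with $M,M'$ the standard Lagrangians. Let $h\in G$ act by $\ell^{-1}$ on $M$ and by $1$ on $M'$. A point $x\in\Gamma\backslash G$ determines $A$ together with
$$
D=x(\ell^{-1}M'/M'),\qquad H=x(\ell^{-j}M/M),
$$
and $xh^j$ determines $A/H$. The integral symplectic group is transitive on the pairs $(D,H)$ with $D\cap H=0$. So for every function $\varphi$ on $\widetilde X$, viewed as a $K(\ell)$-fixed vector in $L^2(\Gamma\backslash G)$,
$$
\langle U_j\psi,\varphi\rangle=\int_{\Gamma\backslash G}\psi(xh^j)\,\overline{\varphi(x)}\,dx .
$$
On the right we may replace $\varphi$ by its projection onto $\mathcal H$, which is still $K(\ell)$-fixed.

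As $g\ge2$, Oh's theorem [22, Thm. 1.1] applies. For a unitary representation of $G$ without non-zero $G^+$-fixed vectors, and for $K$-finite unit vectors $v,v'$, it gives
$$
|\langle h^jv,v'\rangle|\le C\bigl(\dim\langle Kv\rangle\,\dim\langle Kv'\rangle\bigr)^{1/2}(j+1)\,\ell^{-j/2}.
$$
Here we have used only the highest root in Oh's bound. In our case both dimensions are at most $[K:K(\ell)]$, and $(j+1)\ell^{-j/2}\le C\ell^{-j/4}$. This proves the lemma. ∎

*Remark 6.4.* The spectral estimate is used only for the steps after $\log_\ell p$. Any exponential decay in Lemma 6.3 that is uniform in $p$ would give the same location of the cutoff, with a different $\kappa$. This is why the failure of the Ramanujan property found in [16] does not affect the result. We have not tried to optimise $\kappa$.

*Remark 6.5.* The upper bound in Theorem 6.1 is an average over the starting vertex. By Markov's inequality,
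$$
\Delta_k(A)\le C(p/\ell^k)^{\kappa/2}
$$
for all $A$ outside a set of measure at most $(p/\ell^k)^{\kappa/2}$. We do not prove this bound for every vertex, so Corollary 6.2 does not determine the diameters studied in [12]. Nor do we treat cutoff for the simple random walk, whose paths also compose to isogenies with kernels that are not free.
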